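\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cir}[1]{\|#1\|_{\mathbb T}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Recovering a String of Probabilities up to Alignment:\\ Tight Bounds for Generalized Trace Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In generalized trace reconstruction, the unknown is a string $x\in[0,1]^n$. Each sample is made by flipping coins with biases $x_1,\ldots,x_n$ and passing the outcomes through a deletion channel. Rivkin, Valiant and Valiant showed that estimating $x$ coordinate by coordinate requires $2^{\Omega(\sqrt n)}$ traces. Their two hard strings are nearly translates of each other, so it remained unclear whether the content of $x$ is hard to learn, or only its alignment.

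We resolve this. For every fixed deletion probability and every sufficiently small fixed $\eps>0$, the number of traces necessary and sufficient to recover a worst-case $x$ within edit distance $\eps n$ is
\[
\exp\Big((\log n)^{(1/2+o(1))\log\log n}\Big),
\]
with logarithms to base 2. So the exponential hardness disappears once alignment errors are allowed. Yet the problem is not quasipolynomial, and is therefore strictly harder than exact reconstruction of binary strings. We also determine the doubly logarithmic sample complexity, up to a constant factor, for every accuracy down to $\eps=1/n$.
\end{abstract}

\section{Introduction}

Trace reconstruction~\cite{BKKM} asks how many independent outputs of a deletion channel determine its $n$-bit input. The answer is now known to be superpolynomial~\cite{OAI3} and at most quasipolynomial~\cite{BVW}. Rivkin, Valiant and Valiant~\cite{RVV} proposed a version in which the input itself varies from trace to trace, as a genome varies from cell to cell.

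\begin{definition}[\cite{RVV}]
Fix a deletion probability $\delta\in(0,1)$. A \emph{trace} of $x\in[0,1]^n$ is obtained by drawing independent bits with means $x_1,\ldots,x_n$, and then discarding each bit independently with probability $\delta$. We write $\mathcal T(x)$ for the law of the surviving word, and $\TV(x,y)$ for the total variation distance between $\mathcal T(x)$ and $\mathcal T(y)$.
\end{definition}

They found strings at $\ell_1$ distance $\Theta(\sqrt n)$ with $\TV\le e^{-\Omega(\sqrt n)}$, and gave an algorithm for random $x$ and small $\delta$. Their hard pair places one smooth bump on the even positions or on the odd positions. Shifting one string by a single place makes the two agree up to $\ell_1$ error $O(1)$. To learn whether anything besides alignment is hard, we measure error in edit distance, as is customary in approximate trace reconstruction~\cite{DRRS}.

\begin{definition}
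An \emph{alignment} of strings $u,u'$ over $[0,1]$ is an order-preserving pairing of some entries of $u$ with entries of $u'$. A pair $(u_i,u'_j)$ costs $|u_i-u'_j|$, and each unpaired entry costs 1. The metric $\ed(u,u')$ is the least total cost. Let $T(n,\eps)$ be the least number of traces from which one can output, for every $x\in[0,1]^n$, a string $\hat x$ with $\ed(x,\hat x)\le\eps n$ with probability at least $2/3$.
\end{definition}

For equal lengths, $\ed$ is at most the $\ell_1$ distance, and equals it when $\ed<2$. Thus $\eps=1/n$ is coordinatewise recovery. Throughout, $\delta$ is fixed, constants may depend on it, $n$ is large, $\log$ is to base 2, and
\[
h=\log\log n .
\]
Our first result is that allowing alignment errors does not make the problem quasipolynomial.

\begin{theorem}\label{thm:lower}
There is $\eps_0=\eps_0(\delta)>0$ such that, for all large $n$, some $x,y\in[\frac14,\frac34]^n$ satisfy
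\[
\ed(x,y)>2\eps_0n\qquad\text{and}\qquad \TV(x,y)\le\exp\big(-2^{h^2/2-O(h\log h)}\big).
\]
\end{theorem}

Our second result matches this bound for every string, and recovers all sufficiently long intervals at once. We extend strings by zeros on both sides, and write $x[U]$ for the entries indexed by an interval $U$.

\begin{theorem}\label{thm:upper}
Let $1/n\le\eps\le1/2$ and, for a suitable constant $C$, let
\[
\Gamma=\eps^{-3}\,2^{\,h^2/2+Ch\log(h+\log(1/\eps))}.
\]
From $\exp(O(\Gamma))$ traces of any $x\in[0,1]^n$ one can output $\hat x$ such that, with probability at least $2/3$:
\begin{enumerate}
\item $\ed(x,\hat x)\le\eps n$;
\item for every interval $U=\{a+1,\ldots,a+L\}\subseteq[n]$ with $L\ge\eps^{-2}\log^9n$, there is a shift $|s|\le\lceil\log n\rceil^2\sqrt a$ with $\ed(x[U],\hat x[U+s])\le\eps L$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For fixed $\eps\le\eps_0$ we have $\log\log T(n,\eps)=\frac12h^2+O(h\log h)$. Uniformly over $1/n\le\eps\le\eps_0$ we have $\log\log T(n,\eps)=\Theta\big(h^2+\log(1/\eps)\big)$.
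\end{corollary}

\subsection{Discussion}

The example of~\cite{RVV} lives on an interval of length about $\sqrt n$. Recovering that interval to a small constant relative error takes $2^{\Omega(\sqrt n)}$ traces in $\ell_1$. By Theorem~\ref{thm:upper}, the same relative error in edit distance takes $\exp(n^{o(1)})$ traces, for this and every other string. More generally, error $n^{1-c}$ takes at most $\exp(n^{3c+o(1)})$ traces.

One aim of~\cite{RVV} was to learn how much harder strings of probabilities are than binary strings. Binary strings can be recovered exactly from $\exp((\log n)^{O(1)})$ traces~\cite{BVW}. Theorem~\ref{thm:lower} shows that no such bound holds for probabilities, even for approximate recovery, and Theorem~\ref{thm:upper} shows that the exponent only grows to $(\frac12+o(1))\log\log n$.

The upper bound also applies to binary strings observed with unknown, site-specific substitution rates. If every $x_i$ is within $\frac12-\gamma$ of a bit $z_i$, rounding $\hat x$ recovers $z$ within edit distance $\eps n/\gamma$. The algorithm of~\cite{BVW} starts from the first position at which two candidates differ, and needs them to agree before it. That structure is absent here.

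Our results concern sample complexity. The estimator searches an exponentially large set, and we leave a comparably fast algorithm open. We do not narrow the remaining gap for exact binary reconstruction.

\subsection{Related Works}

For binary strings, the bounds $\tilde\Omega(n^{3/2})$ and $\exp(\tilde O(n^{1/5}))$ of Chase~\cite{Chase1,Chase2} were superseded in 2026. Burudgunte, Valiant and Wang~\cite{BVW} obtained a quasipolynomial upper bound by an induction that squares the length scale at each step. Preprints of OpenAI lower this to $\exp((\log n)^{3+o(1)})$~\cite{OAI2} and prove a lower bound of $n^{\Omega(\log\log n)}$~\cite{OAI3}. Approximate reconstruction was introduced in~\cite{DRRS} and has mostly been studied for random binary strings~\cite{CP,CDL22}. We know of no earlier $\exp(n^{o(1)})$ upper bound for worst-case strings of probabilities.

Our lower bound builds on the idea of~\cite{RVV} that an oscillation under a smooth envelope is erased by a random shift. From~\cite{OAI3} we take the idea of carrying, through a recursion, the overlap between the trace laws of consecutive powers of a word. Lemma~\ref{lem:blur} is a variant of their lifting lemma. Signals whose frequencies satisfy no short integer relation are known to be hard for multi-reference alignment~\cite{BNR}. Recursive constructions of words far apart in edit distance appear in~\cite{Feldman,AKO}.

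Our upper bound uses a tree of samples at varying precisions, as in the edit distance algorithm of Andoni, Krauthgamer and Onak~\cite{AKO}. It also uses extrapolation in the deletion rate, which Chen, De, Lee, Servedio and Sinha~\cite{CDL21} used to count subwords.

\section{Techniques}

Both bounds come from the same product. Over a distance $L$, deletions blur positions by about $\sqrt L$, so the natural scales are $2^{2^j}$ for $j\le h$. At scale $j$ there are $2^{\Theta(2^j)}$ possible shifts, and about $2^j$ observations are needed to rule them all out. Each observation is itself a test at the previous scale. The total is about $\prod_{j\le h}2^j\approx2^{h^2/2}$.

\subsection{Lower Bound}

Suppose we have blocks $X(\theta)$, indexed by a circle, that are far apart in edit distance but have trace laws within $e^{-\lambda}$ of each other. Arrange such blocks in $N$ rows and $m$ columns, and concatenate the rows. In column $i$, let $\theta$ oscillate from row to row with a random frequency $\omega_i$ and a common phase $\phi$. The oscillation fades in and out smoothly, which is possible because the entries are real numbers.

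With $m\gg\log N$, no row for one phase resembles any row for a different phase. So the new strings are again far apart. On the other hand, a trace does not reveal row numbers exactly. A statistic can therefore see $\phi$ only by combining columns whose frequencies nearly cancel. This takes $D\approx\log N/(\log\log N)^{O(1)}$ columns, and each costs a factor of about $e^{-\lambda}$. One step thus multiplies $\lambda$ by about $D$.

The fading acts on the parameter $\theta$, whose changes are almost invisible. Fading the entries themselves would create visible landmarks, from which rows could be counted.

\subsection{Algorithms and Analysis}

It suffices to distinguish any two strings that are far in edit distance. From traces we can emulate a reader who inspects $M$ bits, in contiguous windows, at a cost of $e^{O(M)}$ samples. The reader does not know exactly where the windows are. The position errors are hierarchical, however: two windows at distance $L$ have errors that differ by about $\sqrt L$.

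We choose the windows by recursive sampling, so that \emph{every} hierarchical pattern of errors leaves at least one window on which the two strings differ substantially. A window is long enough to expose such a difference reliably. The test then asks whether some pattern of errors explains all the bits that were read.

\section{Hardness for Worst-Case Strings}

Write $\ee(t)=e^{2\pi\sqrt{-1}\,t}$, and $\cir t$ for the distance from $t$ to $\mathbb Z$. We work with complex linear combinations of binary words, multiplied by concatenation and measured in the $\ell_1$ norm $\|\cdot\|$. This norm is submultiplicative, and probability distributions have norm 1. For $z\in\mathbb C$ put
\[
[z]=\delta\cdot\varnothing+(1-\delta)\big(z\cdot\mathtt 1+(1-z)\cdot\mathtt 0\big).
\]
Then $\mathcal T(x)=[x_1]\cdots[x_n]$, and this formula defines $\mathcal T$ for complex $x$ as well.

For $\kappa\ge1$, call a distribution $B$ \emph{$\kappa$-blurring} if $\|B^M-B^{M+1}\|\le\sqrt{\kappa/M}$ for all $M\ge1$.

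\begin{lemma}\label{lem:blur}
There is an absolute constant $C_0$ such that, for distributions $B,B'$ and positive integers $M_0,P$:
\begin{enumerate}
\item If $\|B^{M_0}-B^{M_0+1}\|\le1$, then $B$ is $C_0M_0$-blurring.
\item If $B$ is $\kappa$-blurring and $\|B'-B^P\|\le1/(22P\kappa)$, then $B'$ is $5C_0P\kappa$-blurring.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|t|\le\frac12$ let $G(t)=\frac12(B^{M_0}+\ee(t)B^{M_0+1})$. The two distributions share mass at least $\frac12$, so $\|G(t)\|\le\frac12(1+\cos\pi t)\le e^{-2t^2}$. Put $M_k=(2k+1)M_0+k$. In $G(t)^{2k+1}$, the coefficients of $\ee(kt)$ and $\ee((k+1)t)$ are $cB^{M_k}$ and $cB^{M_k+1}$, where $c=\binom{2k+1}{k}2^{-2k-1}=\Omega((k+1)^{-1/2})$. Fourier inversion gives
\[
c\,\|B^{M_k}-B^{M_k+1}\|\le\int_{-1/2}^{1/2}2\pi|t|\,e^{-2(2k+1)t^2}\,dt=O\Big(\frac1{k+1}\Big).
\]
The norm $\|B^M-B^{M+1}\|$ is nonincreasing in $M$. For $M\ge M_0$, take the largest $k$ with $M_k\le M$, and note that $M<4(k+1)M_0$. For $M<M_0$, the norm is at most 2. This proves the first part.

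For the second, let $M_0=\lceil4P\kappa\rceil\le5P\kappa$. Then $\|B^{PM_0}-B^{P(M_0+1)}\|\le P\sqrt{\kappa/(PM_0)}\le\frac12$. Replacing $B^P$ by $B'$ adds at most $(2M_0+1)/(22P\kappa)\le\frac12$, so the first part applies to $B'$.
\end{proof}

We now fix the parameters. Let $j_0$ be a large constant. For $j\ge j_0$ set
\[
N_j=2^{j2^j},\quad m_j=8^j,\quad D_j=\lfloor2^j/j^3\rfloor,\quad \gamma_j=2^{-j},\quad \tau_j=2^{-18j},\quad K_j=1/\tau_{j+1}.
\]
Put $s_j=50\gamma_j$ and $\bar s_j=\sum_{j_0\le i<j}s_i\le\frac12$. Starting from $\ell_{j_0}=2^{j_0}$, $w_{j_0}=1$, $\lambda_{j_0}=4^{j_0}$ and $\kappa_{j_0}=2^{j_0^2}$, define
\[
\ell_{j+1}=N_jm_j\ell_j,\qquad w_{j+1}=\frac{w_j}{20K_j},\qquad \lambda_{j+1}=\frac{D_j\lambda_j}2,\qquad \kappa_{j+1}=5C_0N_jm_j\kappa_j.
\]
Since $\sum_{i<j}i2^i=(j-2)2^j+2$, we have, with implied constants independent of $j_0$,
\begin{equation}\label{eq:par}
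4^j\le\lambda_j\le2^{j^2},\qquad \log(1/w_j)=O(j^2),\qquad \log(N_j/\kappa_j)\ge2^{j+1}-O(j^2).
\end{equation}

\begin{proposition}\label{prop:family}
If $j_0$ is large enough, there are $\eps_*\in(0,1)$ and maps $X_j:\mathbb R/\mathbb Z\to[\frac14,\frac34]^{\ell_j}$ for $j\ge j_0$, whose coordinates extend to entire functions, such that $A_j(\theta)=\mathcal T(X_j(\theta))$ satisfies the following.
\begin{itemize}
\item[(a)] $\|A_j(\theta)-A_j(0)\|\le e^{-\lambda_j}$ whenever $|\Im\theta|\le w_j$.
\item[(b)] $A_j(0)$ is $\kappa_j$-blurring.
\item[(c)] If $\cir{\theta-\theta'}\ge\tau_j$, then all contiguous substrings $u$ of $X_j(\theta)$ and $u'$ of $X_j(\theta')$ satisfy
\[
\ed(u,u')\ge\eps_*\big((1-\bar s_j)(|u|+|u'|)-s_j\ell_j\big).
\]
\end{itemize}
\end{proposition}

The proof is by induction on $j$, and runs through Lemma~\ref{lem:far}.

\paragraph{The base case.}
Let $X_{j_0}(\theta)$ consist of $\ell_{j_0}/2$ repetitions of the pair
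\[
\tfrac12-\eta(2+\sin2\pi\theta),\qquad\tfrac12+\eta(2+\cos2\pi\theta).
\]
As $\eta\to0$, $A_{j_0}(\theta)$ tends to $[\frac12]^{\ell_{j_0}}$ uniformly on $|\Im\theta|\le1$. So (a) holds for small $\eta>0$.

The norm $\|[\frac12]^M-[\frac12]^{M+1}\|$ is the distance between two binomial laws, and tends to 0. By Lemma~\ref{lem:blur}, $[\frac12]$ is $O(1)$-blurring, and $A_{j_0}(0)$ is $O(2^{j_0})$-blurring for small $\eta$. This gives (b).

If $\cir{\theta-\theta'}\ge\tau_{j_0}$, then the two sines or the two cosines differ by at least $2\tau_{j_0}$. So every second entry of either string is at distance at least $2\eta\tau_{j_0}$ from all entries of the other. Hence $\ed(u,u')\ge\eta\tau_{j_0}(\max(|u|,|u'|)-1)$, which gives (c) with $\eps_*=\eta\tau_{j_0}/2$.

\paragraph{The inductive construction.}
Assume (a)--(c) at level $j$. We drop the subscript $j$, write $w',\lambda',\tau',X',A'$ for level $j+1$, and put $B=A(0)$. Let
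\[
H=\lceil\lambda'/w'\rceil,\qquad \zeta=\tfrac18(3Hm)^{-D},\qquad \mu=\frac{2(H+1)}{\gamma N}.
\]
By~\eqref{eq:par}, $\log H=O(j^2)$ and $\log(1/\zeta)=O(2^j/j)$.

Convolve the indicator of $[\frac32\gamma N,(1-\frac32\gamma)N]$ with $H+1$ uniform densities on the centered interval of length $\gamma N/(H+1)$. The result is a $C^H$ function $a:\mathbb R\to[0,1]$. It vanishes outside $[\gamma N,(1-\gamma)N]$, equals 1 on $[2\gamma N,(1-2\gamma)N]$, and has $|a^{(k)}|\le\mu^k$ for $k\le H$.

Given $\omega_i,\psi_i\in\mathbb R/\mathbb Z$ for $i\in[m]$, let
\[
\theta_{v,i}(\phi)=K\,a(v)\sin2\pi(\phi+\psi_i+v\omega_i),\qquad v\in[N],\ i\in[m].
\]
Define $X'(\phi)$ as the concatenation of the blocks $X(\theta_{v,i}(\phi))$ in lexicographic order of the cells $(v,i)$.

Call two points of the circle \emph{close} if their distance is less than $\tau$. A \emph{matching} of two sequences is an order-preserving pairing of close entries.

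\begin{lemma}\label{lem:freq}
The $\omega_i$ and $\psi_i$ can be chosen so that:
\begin{enumerate}
\item $\cir{\sum_{k\le r}\chi_k\omega_{i_k}}\ge\zeta$ for all $r\le D$, all $i_k\in[m]$, and all integers $|\chi_k|\le H$ with $\sum_k\chi_k\ne0$.
\item If $\cir{\phi-\phi'}\ge\tau'$, every matching of $(\theta_{v,i}(\phi))$ with $(\theta_{v,i}(\phi'))$ has at most $10\gamma Nm$ pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all of them independently and uniformly. In part 1 there are at most $(3Hm)^D$ sums, each uniform on the circle. So part 1 fails with probability at most $1/4$.

For part 2, call row $v$ \emph{full} if $a(v)=1$. We show that, with probability at least $3/4$, no full row $v$ for $\phi$ and full row $v'$ for $\phi'$ have a matching of size $\gamma m$. This suffices. Each side has at most $4\gamma N$ rows that are not full, accounting for $8\gamma Nm$ pairs in all. The other pairs of a matching lie in at most $2N$ pairs of rows.

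Round $\phi,\phi'$ to the nearest multiples of $\tau\tau'/16$. Then $\cir{\phi-\phi'}\ge\tau'/2$, and close entries remain within $2\tau$. Fix $v,v'$ and the rounded phases. If $\alpha$ is uniform, $K'\ge1$ and $c$ is real, then
\begin{equation}\label{eq:sin}
\Pr\big[\cir{K'\sin2\pi\alpha-c}\le2\tau\big]=O(\sqrt\tau).
\end{equation}
Indeed, $|\sin2\pi\alpha|\ge1-\tau$ has probability $O(\sqrt\tau)$. Elsewhere the sine has density $O(\tau^{-1/2})$, and the admissible values have measure $O(\tau)$.

By~\eqref{eq:sin}, entries in columns $i\ne i'$ are within $2\tau$ with probability $O(\sqrt\tau)$. For $i=i'$, condition on $\omega_i$ and put $t=\phi'-\phi+(v'-v)\omega_i$. The difference of the entries is distributed as $2K|\sin\pi t|\sin2\pi\alpha$. So~\eqref{eq:sin} applies when $\cir t\ge\tau'/2$. This always holds if $v=v'$, and otherwise fails with probability $\tau'$.

Let $s=\gamma m=4^j$. There are $\binom ms^2\le(e/\gamma)^{2s}$ order-preserving sets of $s$ pairs of columns. A pair shares a column with at most two others, so each set contains $s/3$ pairs with disjoint columns. The corresponding events are independent. As $\tau=\gamma^{18}$, some set succeeds with probability at most $(e/\gamma)^{2s}O(\gamma^3)^s\le2^{-s}$. There are only $2^{O(j2^j)}$ choices of $v,v'$ and rounded phases, so a union bound finishes the proof.
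\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem:close}
Properties (a) and (b) hold at level $j+1$.
\end{lemma}
\begin{proof}
Telescoping gives $\|A'(0)-B^{Nm}\|\le Nme^{-\lambda}$. Since $\lambda\ge4^j$ and $\log(N^2m^2\kappa)=O(j2^j)$, this is at most $1/(22Nm\kappa)$. Lemma~\ref{lem:blur} gives (b).

\emph{Expansion.} Suppose $z\in\mathbb C$ is within $w'$ of $[0,1]$ and $|\Im\alpha|\le2w'$. Then
\[
|\Im(Kz\sin2\pi\alpha)|\le K(\sinh4\pi w'+w'\cosh4\pi w')\le20Kw'=w.
\]
Expand in a Fourier series in $\alpha$. Shifting the contour and using (a), for such $z$ we get
\begin{equation}\label{eq:F}
A(Kz\sin2\pi\alpha)=B+\sum_{\chi\in\mathbb Z}F_\chi(z)\,\ee(\chi\alpha),\qquad \|F_\chi(z)\|\le e^{-\lambda-4\pi w'|\chi|}.
\end{equation}
Each $F_\chi$ is entire, and $F_\chi(0)=0$.

Fix $|\Im\phi|\le w'$ and substitute~\eqref{eq:F} into $A'(\phi)=\prod_{v,i}A(\theta_{v,i}(\phi))$. A term of the expansion consists of marked cells $(v_1,i_1)<\cdots<(v_r,i_r)$ and integers $\chi_1,\ldots,\chi_r$, with a factor $B$ in each unmarked cell. Its norm is at most $\prod_kb(\chi_k)$, where $b(\chi)=e^{-\lambda-2\pi w'|\chi|}$. We have $\sum_\chi e^{-\pi w'|\chi|}\le1/w'$, and~\eqref{eq:par} gives
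\[
\beta:=Nme^{-\lambda}/w'\le e^{-\lambda/2}.
\]

Terms with $\sum_k\chi_k=0$ do not depend on $\phi$. It therefore suffices to bound the sum of all other terms by $\frac12e^{-\lambda'}$. Those with $r>D$ contribute at most
\[
\sum_{r>D}\beta^r\le2e^{-\lambda/2}e^{-\lambda'}.
\]
Those with some $|\chi_k|>H$ contribute at most $e^{-\pi w'H}\sum_{r\ge1}\beta^r\le e^{-\pi\lambda'}$.

\emph{Translation classes.} Group the remaining terms by fixing $r$, the $i_k$, the $\chi_k$ and the offsets $t_k=v_k-v_1$. Only $v=v_1$ varies within a class. The class sum is
\[
c\sum_v\ee(v\Omega)\,W(v),\qquad \Omega=\sum_k\chi_k\omega_{i_k},\qquad |c|\le e^{2\pi w'\sum_k|\chi_k|}.
\]
Here $W(v)=B^{p(v)}\,Y(v)\,B^{q(v)}$, where
\[
Y(v)=F_{\chi_1}(a(v+t_1))\,B^{g_1}\cdots B^{g_{r-1}}\,F_{\chi_r}(a(v+t_r)),
\]
the exponents $g_k$ do not depend on $v$, and
\[
p(v)=m(v-1)+i_1-1,\qquad q(v)=m(N-v-t_r+1)-i_r.
\]
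The function $Y$ is defined for all real $v$. It vanishes unless $\gamma N\le v\le(1-\gamma)N-t_r$. Extend $W$ by zero to all integers.

Let $\nabla$ be the forward difference. Then $\nabla^HW(v)\ne0$ for at most $N$ integers $v$. For each of these, $p$ and $q$ are at least $\gamma N/2$ throughout $[v,v+H]$. We bound differences of order $k\le H$ of the three factors of $W$ on this range.

Up to sign, a $k$th difference of $B^{p(\cdot)}$ or $B^{q(\cdot)}$ is $(1-B^m)^kB^M$ with $M\ge\gamma N/2$. Split $B^M$ into $k$ powers, each with exponent at least $\gamma N/(4H)$. By (b), the norm is at most $\xi_1^k$, where
\[
\xi_1=m\sqrt{4H\kappa/(\gamma N)}.
\]

To bound $Y^{(k)}$ at a real point, replace each $a(\cdot+t_l)$ by its Taylor polynomial of degree $H$ at that point. This leaves the derivative unchanged. On the complex disc of radius $w'/(2\mu)$, each polynomial stays within $e^{w'/2}-1\le w'$ of $[0,1]$. Cauchy's estimate and~\eqref{eq:F} give
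\[
\|\nabla^kY\|\le\sup\|Y^{(k)}\|\le\xi_2^k\prod_le^{-\lambda-4\pi w'|\chi_l|},\qquad \xi_2=2H\mu/w'.
\]

By~\eqref{eq:par}, $\xi_1$ and $\xi_2$ are at most $2^{-2^j+O(j^2)}\le\zeta/3$. The discrete Leibniz rule writes $\nabla^HW$ as $3^H$ products of such differences, each of total order $H$. Hence
\[
|c|\,\|\nabla^HW(v)\|\le\zeta^H\prod_kb(\chi_k).
\]
By Lemma~\ref{lem:freq}, $|\ee(-\Omega)-1|\ge4\zeta$. Summing by parts $H$ times shows that the class sum has norm
\[
\frac{|c|}{|\ee(-\Omega)-1|^H}\Big\|\sum_v\ee(v\Omega)\nabla^HW(v)\Big\|\le N4^{-H}\prod_kb(\chi_k).
\]
Given $r$ and the $\chi_k$, there are at most $m(Nm)^{r-1}$ classes. So all classes together contribute at most $4^{-H}\sum_{r\ge1}\beta^r\le4^{-H}$. Finally, $2e^{-\lambda/2}e^{-\lambda'}+e^{-\pi\lambda'}+4^{-H}\le\frac12e^{-\lambda'}$.
\end{proof}

\begin{lemma}\label{lem:far}
Suppose that $(\theta_p)_{p\le P}$ and $(\theta'_p)_{p\le P}$ have no matching with more than $Z$ pairs. Then all contiguous substrings $u$ of $X(\theta_1)\cdots X(\theta_P)$ and $u'$ of $X(\theta'_1)\cdots X(\theta'_P)$ satisfy
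\[
\ed(u,u')\ge\eps_*\big((1-\bar s_{j+1})(|u|+|u'|)-(4s_j+2Z)\ell\big).
\]
In particular, (c) holds at level $j+1$.
\end{lemma}
\begin{proof}
We may assume that $u$ and $u'$ are nonempty. View an optimal alignment as a monotone lattice path, and cut it whenever either coordinate passes into a new block. This gives at most $(|u|+|u'|)/\ell+4$ pieces $(u_t,u'_t)$. Piece $t$ lies in a pair of blocks $(p_t,p'_t)$, and both indices are nondecreasing in $t$.

If the parameters of these two blocks are not close, apply (c) to the piece. If they are close, use
\[
\ed(u_t,u'_t)\ge\big||u_t|-|u'_t|\big|\ge\eps_*\big(|u_t|+|u'_t|-2\min(|u_t|,|u'_t|)\big).
\]
The close pairs $(p_t,p'_t)$ form a bipartite graph in which any set of disjoint edges is a matching of the two sequences. By K\H{o}nig's theorem, at most $Z$ blocks cover its edges. So the minima above sum to at most $Z\ell$. Adding over the pieces proves the inequality.

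For (c), take $Z=10\gamma Nm$ from Lemma~\ref{lem:freq}. Then $(4s_j+2Z)\ell\le25\gamma Nm\ell=s_{j+1}\ell_{j+1}$.
\end{proof}

This completes the proof of Proposition~\ref{prop:family}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take the largest $J$ with $\ell_J\le\sqrt n$. Since $\log\ell_{J+1}=O(J2^J)$, we have $h-O(\log h)\le J\le h$. Therefore
\[
\log\lambda_J\ge\sum_{j_0\le j<J}(j-3\log j-2)\ge\tfrac12h^2-O(h\log h).
\]
Let $x$ and $y$ consist of $\lfloor n/\ell_J\rfloor$ copies of $X_J(0)$ and of $X_J(\frac12)$ respectively, padded to length $n$ with entries $\frac12$. Telescoping and (a) give $\TV(x,y)\le ne^{-\lambda_J}$, and $\log n=o(\lambda_J)$. Lemma~\ref{lem:far} with $Z=0$ gives $\ed(x,y)\ge\eps_*n-O(\sqrt n)$. Take $\eps_0=\eps_*/4$.
\end{proof}

\section{Reconstruction of Worst-Case Strings}

Put $\rho=\lceil\log n\rceil^2$. Theorem~\ref{thm:upper} will follow from a statement about pairs of strings.

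\begin{proposition}\label{prop:sep}
Let $x,y\in[0,1]^n$, and let $U=\{a+1,\ldots,a+L\}\subseteq[n]$ with $L\ge\eps^{-2}\log^9n$. Suppose that $\ed(x[U],y[U+s])>\eps L$ for all integers $|s|\le\rho\sqrt a$. Then $\TV(x,y)\ge\exp(-O(\Gamma))$.
\end{proposition}

We first describe the access that traces provide. Draw independent hidden bits with means $x_1,x_2,\ldots$, recalling that $x_i=0$ for $i>n$, and place a head at position 0. A \emph{$u$-move} advances the head by $g\ge1$ places with probability $(1-u)u^{g-1}$. A \emph{skip} is a $\delta$-move. A \emph{read} is a $u$-move followed by recording the bit under the head.

A \emph{reader} performs skips and exactly $M$ reads, on a possibly random schedule chosen in advance. It then accepts or rejects according to the recorded bits. Let $F_x(u)$ be its acceptance probability. When $u=0$, consecutive reads record consecutive bits.

\begin{lemma}\label{lem:extra}
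For every reader, $\TV(x,y)\ge e^{-O(M)}\,|F_x(0)-F_y(0)|^{O(1)}$.
\end{lemma}
\begin{proof}
Conditioning on the lengths of the $M$ reading moves gives
\[
F_x(u)=\sum_{g_1,\ldots,g_M\ge1}c_x(g)\prod_{k=1}^M(1-u)u^{g_k-1},
\]
with $c_x(g)\in[0,1]$ independent of $u$. Thus $F=F_x-F_y$ is analytic in the unit disc, and $|F(u)|\le(2/(1-|u|))^M$.

For $\delta\le u<1$, the reader can be run on one trace padded with zeros. A skip goes to the next symbol of the trace. A read goes forward, stopping at each symbol with probability $(1-u)/(1-\delta)$. Hence $|F(u)|\le\TV(x,y)$ for these $u$.

Consider the disc $|u|<(3+\delta)/4$ slit along $[\delta,(1+\delta)/2]$. Let $c>0$ be the harmonic measure of the slit at 0. Subharmonicity of $\log|F|$ gives $|F(0)|\le\TV(x,y)^c\,(8/(1-\delta))^M$.
\end{proof}

It remains to design a reader with $M\le\Gamma$ that distinguishes $x$ from $y$ when $u=0$. Let
\[
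i_0=\lceil\log(2/\eps)\rceil,\qquad I=i_0+2\lceil h\rceil+2,\qquad Q=2^{I+2}\rho,\qquad L_j=Q^2\,2^{2^j}.
\]
Then $L_0=O(\eps^{-2}\log^8n)<L$. Let $J$ be least with $L_J\ge L$, so that $1\le J\le\lceil h\rceil$. Decrease $L_J$ to the least multiple of $L_{J-1}$ that is at least $L$. Now $L\le L_J<2L$. For $1\le j\le J$ put
\begin{equation}\label{eq:R}
R_j=\lfloor\rho\sqrt{L_j}\rfloor\le2^{-I-2}L_{j-1}.
\end{equation}

Partition $[L_J]$ into consecutive intervals of length $L_j$. Their intersections with $[L]$, some possibly empty, are the \emph{blocks of level $j$}. They form a tree with root $[L]$, whose \emph{leaves} are the blocks of level 0. For a block $V$ of level $j$ and integers $s,s'$, let
\[
\Delta(V,s,s')=\ed(x[V+s],y[V+s'])/L_j\in[0,1].
\]
This is at most the average of $\Delta(W,s,s')$ over the children $W$ of $V$.

\begin{definition}
A \emph{labeling} of $V$ assigns an integer $o(W)$ to $V$ and to each of its descendants, so that the label of a level-$j$ block differs from those of its children by at most $R_j$. A set $\mathcal S$ of leaves \emph{separates} $(V,s,s')$ if, for any two labelings with $o(V)=s$ and $o'(V)=s'$, some $W\in\mathcal S$ below or equal to $V$ has $\Delta(W,o(W),o'(W))\ge2^{-I}$.
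\end{definition}

Set $k_j=\lceil2\ln(2R_{j+1}+1)\rceil+1$ for $j<J$, and $k_J=\lceil\ln n\rceil+1$. Let $\Pi_j=\prod_{l=1}^j16I^2k_l$.

\begin{lemma}\label{lem:hit}
For each block $V$ of level $j$ and each integer $0\le i\le I-2j$, there is a random set $\mathcal S(V,i)$ of at most $2^i\Pi_j$ leaves with the following property. For any fixed $s,s'$ with $\Delta(V,s,s')\ge2^{-i}$, it separates $(V,s,s')$ with probability at least $1-e^{-k_j}$.
\end{lemma}
\begin{proof}
For $j=0$ take $\{V\}$. Let $j\ge1$. For each $i'\in\{0,\ldots,i+1\}$, make $8Ik_j2^{i-i'}$ independent draws. A draw consists of a uniform child $W$ and a fresh copy of $\mathcal S(W,i'+1)$. Let $\mathcal S(V,i)$ be the union of these copies. There are at most $I$ values of $i'$, so its size is at most $2^i\cdot16I^2k_j\Pi_{j-1}$.

Fix $s,s'$ as in the statement. Let $\pi_{i'}$ be the fraction of children with $\Delta(W,s,s')\ge2^{-i'}$. Averaging gives
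\[
2^{-i}\le2^{-i-1}+\sum_{i'=0}^{i+1}2^{1-i'}\pi_{i'},
\]
so $\pi_{i'}\ge2^{i'-i-2}/I$ for some $i'$. Consider a child counted by this $\pi_{i'}$. Shifting an interval by $t$ changes its content by at most $2|t|$ in edit distance. So~\eqref{eq:R} gives
\[
\Delta(W,s+t,s'+t')\ge2^{-i'}-2^{-I}\ge2^{-i'-1}\qquad\text{for all }|t|,|t'|\le R_j.
\]
By induction and a union bound, $\mathcal S(W,i'+1)$ separates all these triples with probability at least $1-(2R_j+1)^2e^{-k_{j-1}}\ge\frac12$. In that case it separates $(V,s,s')$. Each draw for this $i'$ therefore succeeds with probability at least $2^{i'-i-3}/I$, and all fail with probability at most $e^{-k_j}$.
\end{proof}

Under the hypothesis of Proposition~\ref{prop:sep}, $\Delta([L],a,b)\ge2^{-i_0}$ whenever $|b-a|\le\rho\sqrt a$. There are at most $n$ such $b$, and $ne^{-k_J}<1$. So we can fix a set $\mathcal S$ of at most $2^{i_0}\Pi_J$ leaves that separates all these triples. We have $k_j=O(I2^j)$ for $j<J$, and $k_J=O(2^h)$. Hence the number of positions in the leaves of $\mathcal S$ is
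\begin{equation}\label{eq:M}
M\le L_0\,2^{i_0}\,\Pi_J\le\eps^{-3}\,2^{h^2/2+O(h\log I)}\le\Gamma.
\end{equation}
For a leaf $W$, let $\sigma_{W,s,s'}$ be the vector of signs of $x[W+s]-y[W+s']$.

\medskip\noindent\textbf{Algorithm 1: Read and Test.}
\begin{enumerate}
\item If $a\ge1$, skip $r$ times, where $r-1$ is a mode of $\mathrm{Bin}(a-1,1-\delta)$.
\item For rounds $t=1,\ldots,L$: if $t$ lies in a leaf of $\mathcal S$, read. Otherwise skip with probability $1-\delta$, and stay put with probability $\delta$. Let $z_W$ be the bits recorded for the leaf $W$.
\item Accept if some labeling $\tilde o$ of the root has $\tilde o([L])=a$ and, for all $W\in\mathcal S$ and $s'\in\mathbb Z$,
\[
\big|\big\langle\sigma_{W,\tilde o(W),s'},\ z_W-x[W+\tilde o(W)]\big\rangle\big|<2^{-I-1}L_0.
\]
\end{enumerate}

\begin{lemma}\label{lem:test}
This reader has $F_x(0)-F_y(0)\ge(1-\delta)/(2n)$.
\end{lemma}
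\begin{proof}
Let $u=0$. For a block $W$ whose first round is $t+1$, let $o(W)$ be the position of the head after round $t$, minus $t$. For empty blocks use $t=L$. A leaf $W\in\mathcal S$ is read exactly at the positions $W+o(W)$.

Each round advances the head by an independent amount with mean 1 and exponential tails. Step 1 advances it by a sum of at most $a$ geometric variables, with total mean $a+O(1)$. There are $O(n)$ blocks. By Bernstein's inequality, except with probability $O(ne^{-\Omega(\rho)})$, the function $o$ is a labeling and $|o([L])-a|\le\rho\sqrt a$.

Given the motion of the head, the recorded bits are independent. Each leaf has $O(n^2)$ distinct sign vectors, and $2^{-2I}L_0\ge\rho^2$. By Hoeffding's inequality, except with probability $n^{-\omega(1)}$, every sign vector of every $W\in\mathcal S$ has inner product of absolute value less than $2^{-I-1}L_0$ with $z_W$ minus its conditional mean. Let $\mathcal G$ be the event that none of these exceptions occurs.

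Suppose the true string is $x$. Step 1 ends at position $a$ with probability at least $(1-\delta)/n$. If it does and $\mathcal G$ holds, the reader accepts with $\tilde o=o$.

Suppose the true string is $y$ and $\mathcal G$ holds. Take any labeling $\tilde o$ with $\tilde o([L])=a$. By separation, some $W\in\mathcal S$ has $\Delta(W,\tilde o(W),o(W))\ge2^{-I}$. With $\sigma=\sigma_{W,\tilde o(W),o(W)}$,
\[
\big\langle\sigma,\ x[W+\tilde o(W)]-y[W+o(W)]\big\rangle=\big\|x[W+\tilde o(W)]-y[W+o(W)]\big\|_1\ge2^{-I}L_0.
\]
The conditional mean of $z_W$ is $y[W+o(W)]$, so $\tilde o$ fails the test in step 3. Thus $F_y(0)\le n^{-\omega(1)}$.
\end{proof}

Proposition~\ref{prop:sep} follows from~\eqref{eq:M} and Lemmas~\ref{lem:extra} and~\ref{lem:test}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We claim that there is $\tau=\exp(-O(\Gamma))$ such that $\TV(x,\hat x)<\tau$ implies both conclusions. The second conclusion is Proposition~\ref{prop:sep}. The first is its case $U=[n]$, unless $n<\eps^{-2}\log^9n\le\Gamma$. In that case, $\ed(x,\hat x)>\eps n$ gives a position $i$ with $|x_i-\hat x_i|>\eps$. Apply Lemma~\ref{lem:extra} to the reader that makes $i$ reads and accepts if the last bit is 1.

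Let $\mathcal N$ be the set of strings in $[0,1]^n$ whose entries are multiples of $1/\lceil100n/\tau\rceil$. Some $y\in\mathcal N$ has $\TV(x,y)\le\tau/100$. We use the minimum distance estimator~\cite[Chapter 6]{DL}. From $O(\tau^{-2}\log|\mathcal N|)$ samples it selects, with probability at least $2/3$, some $\hat x\in\mathcal N$ with
\[
\TV(x,\hat x)\le3\min_{y\in\mathcal N}\TV(x,y)+\tau/2<\tau.
\]
Since $\log|\mathcal N|=O(n\log(n/\tau))$, this uses $\exp(O(\Gamma))$ traces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $\ed(x,y)>2\eps n$, a successful learner distinguishes $x$ from $y$, so $T(n,\eps)\ge1/(3\TV(x,y))$. Theorems~\ref{thm:lower} and~\ref{thm:upper} now give the first claim. Since $h\log(h+\log n)=O(h^2)$, they also give the second, apart from the lower bound $\Omega(\log(1/\eps))$. We may assume $\eps^{-1/4}\ge\log^2n$, since otherwise $\log(1/\eps)=O(h)$.

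We use the following result of~\cite[Section 3]{RVV}. For $m=2k+1$ and a small absolute constant $c$, let $b_i=c\sqrt m\binom mi2^{-m}$ for $0\le i\le m$. Keeping only the $b_i$ with $i$ even, or only those with $i$ odd, and setting the other entries to zero, gives two strings with $\TV\le e^{-\Omega(\sqrt m)}$.

As in~\cite{DRRS}, repeat each string $\lfloor n/(m+1)\rfloor$ times, and pad with zeros. The results have $\TV\le ne^{-\Omega(\sqrt m)}$. One of them contains $(b_{k-2},0,b_k)$ in every copy. In the other, three consecutive entries either end with a value at most $b_{k-1}$, or equal $(b_{k-1},0,b_{k+1})$. Both $b_k-b_{k-1}$ and $b_{k-1}-b_{k-2}$ are $\Omega(1/m)$. So every alignment pays $\Omega(1/m)$ for each copy, through a mismatch or an unpaired entry, and the edit distance is $\Omega(n/m^2)$. Taking $m$ to be a small multiple of $\eps^{-1/2}$ gives $T(n,\eps)\ge\exp(\Omega(\eps^{-1/4}))$.
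\end{proof}

\end{document}
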